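\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\bR}{{\bf R}}
\newcommand{\bZ}{{\bf Z}}
\newcommand{\bN}{{\bf N}}
\newcommand{\bP}{{\bf P}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cP}{{\cal P}}
\newcommand{\1}{{\bf 1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Mobility edge in a magnetic field: classical percolation and the Lifschitz regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We locate the quantum Hall transition for a strong homogeneous magnetic field $B$ and repulsive Poissonian impurities of finite range and random strength. Let $E_c$ be the percolation threshold of the level sets of the potential. We prove that the $n$-th Landau band is localized outside a window of half-width $B^{-1}\log^4B$ around $nB+E_c$. The Hall conductance increases by one across the window, and the window contains an energy with unbounded transport. This confirms the percolation picture of the integer quantum Hall effect down to the tunnelling scale, up to logarithms. If the density of the impurities is subcritical, then $E_c=0$, and we show that the transition in the lowest band takes place in the Lifschitz regime, at energies $\exp(-B^{1+o(1)})$.
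\end{abstract}

\noindent{\it Running title:} Magnetic Mobility Edge and Percolation.

\section{Introduction}

A mobility edge of the two dimensional random Schr\"odinger operator with a constant magnetic field $B$ is an energy where localization breaks down. In the integer quantum Hall effect, the conductance passes from one plateau to the next at such energies. We study their position when the potential $V$ is generated by repulsive impurities placed by a Poisson process of density $\nu$.

For identical impurities, the integrated density of states $N(E)$ is well understood near the bottom of the spectrum. Its Lifschitz tail is classical for slowly decaying impurities and quantum for rapidly decaying ones \cite{BHKL,E1,HLW}, and Erd\H os \cite{E2} proved that the two effects coexist for Gaussian decay. In the quantum regime $N(E)=E^{2\pi\nu/B+o(1)}$. For a strong field this suggests that a finite part of the lowest Landau band is spread over energies of order $e^{-cB}$. It does not tell which states are localized, and the decay is too slow for the usual passage from Lifschitz tails to localization.

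The physical answer is the {\it percolation picture} \cite{I,KL,Tr}. In a strong field the electron drifts along the level lines of $V$. These lines are closed except at one level $E_c$, so the extended states of the $n$-th band should sit at $nB+E_c$. The picture is expected to be valid until $|E-nB-E_c|$ is of order $1/B$. There tunnelling through the saddle points of $V$ becomes strong and a quantum network model takes over \cite{CC}.

Combes and Hislop \cite{CH2} and Wang \cite{W} turned this idea into proofs of localization for certain lattice potentials. Their models are arranged so that the necessary circuits come from independent percolation on a lattice. Germinet, Klein and Schenker \cite{GKS1} proved the existence of mobility edges, and showed in such a model that they lie within $O(B^{-1}\log B)$ of the Landau levels. Delocalization with closed gaps was treated in \cite{GKS2,GKM}. For Poisson potentials, localization at $B=0$ is due to Germinet, Hislop and Klein \cite{GHK}; see \cite{E3} for a survey of the magnetic case.

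In this paper we prove the percolation picture for an amorphous potential. Here $E_c$ is a nontrivial threshold that is not fixed by any symmetry, the circuits narrow to almost the magnetic length at the saddle points, and the impurity-free regions produce a macroscopic number of almost degenerate states. We also find the scale of the transition at low density, where the classical prediction degenerates.

\subsection{Definitions}

The single-site profile $V^{(0)}\in C^2(\bR^2)$ is radial, and for some $a>0$
\[
 V^{(0)}(x)>0\quad\mbox{if } |x|<a,\qquad V^{(0)}(x)=0\quad\mbox{if } |x|\ge a .
\]
Let $\{x_i\}$ be a Poisson process of density $\nu>0$. The strengths $q_i$ are independent of it and of each other. They take values in $[0,1]$ and have a common density $\mu$ that is Lipschitz and strictly positive on $[0,1]$. We set
\[
 V(x)=\sum_i q_iV^{(0)}(x-x_i),\qquad H=H_0+V,\qquad H_0=\tfrac12\big[(-i\nabla-A)^2-B\big],
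\]
with $A=\frac B2(-x_2,x_1)$. Probability and expectation are denoted by $\bP$ and $\cE$. The spectrum of $H_0$ is $B\bN_0$. That of $H$ is almost surely $[0,\infty)$, because $V$ approximates any nonnegative constant on arbitrarily large boxes. Let $\chi_x$ be the characteristic function of the unit square centered at $x\in\bZ^2$, and let
\[
 \cP_E=\1(H\le E),\qquad N(E)=\cE\Tr\chi_0\cP_E\chi_0,\qquad \la x\ra=1+|x| .
\]

{\bf Classical threshold.} We define
\[
 E_c=\sup\big\{h\in\bR:\ \{V>h\}\mbox{ has an unbounded component almost surely}\big\}.
\]
It does not depend on $B$. Let $\nu_c$ be the critical density for the percolation of Poissonian disks of radius $a$. We will see that $0\le E_c<\infty$, and that $E_c>0$ exactly if $\nu>\nu_c$.

{\bf Localization.} An energy is {\it localized with rate} $m>0$ if it has an open neighborhood $I$ with the following properties. Almost surely the spectrum in $I$ is pure point, and the corresponding eigenfunctions satisfy $\|\chi_x\psi\|\le C_\psi e^{-m|x|_\infty}$. Moreover, for every $s$,
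\begin{equation}\label{dyn}
 \cE\sup_f\|\chi_xf(H)\chi_y\|\le C_s\la x-y\ra^{-s},
\end{equation}
where $f$ runs over the Borel functions with $|f|\le\1_I$.

{\bf Delocalization.} An energy is {\it delocalized} if each of its neighborhoods supports a function $g\in C_0^\infty$ with
\begin{equation}\label{deloc}
 \sup_t\ \cE\,\big\||x|^{10}e^{-itH}g(H)\chi_0\big\|_{HS}^2=\infty .
\end{equation}
By (\ref{dyn}) and the trace bound (\ref{trace}) below, a localized energy is not delocalized.

{\bf Hall conductance.} Following \cite{ASS,BES}, we put
\[
 \sigma(E)=\Tr(\cP_E-u\cP_Eu^*)^3,\qquad u(x)=(x_1\pm ix_2)/|x| ,
\]
whenever the cube is trace class. For the projection onto any one Landau level this trace is $\pm1$, with a sign independent of the level \cite{ASS}. We choose the sign in $u$ so that it is $+1$. For the relation with the Kubo formula see \cite{BES,GKS2}.

\subsection{Results}

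Let
\[
 \delta=B^{-1}\log^4B,\qquad J_n=[nB+E_c-\delta,\ nB+E_c+\delta],
\]
and let $\gamma(E)=\min\{1,\dist(E,E_c+B\bN_0)\}$.

\begin{theorem}\label{main}
For every $\nu>0$ and $n_*\in\bN_0$ there are $B_0,c,\alpha>0$ such that the following hold for $B\ge B_0$.

(i) Every $E\le(n_*+\frac12)B$ outside $J_0\cup\dots\cup J_{n_*}$ is localized with rate $c\,\gamma(E)^\alpha$.

(ii) At such an energy $\sigma(E)$ is almost surely equal to the number of windows $J_n$ below $E$.

(iii) Each of $J_0,\dots,J_{n_*}$ contains a delocalized energy.
\end{theorem}

Thus the mobility edges of the $n$-th band, measured from $nB$, all converge to $E_c$. For $\nu>\nu_c$ they stay away from the Landau levels, which are themselves localized energies. Below the critical density the windows are much smaller.

\begin{theorem}\label{dilute}
Let $\nu<\nu_c$. For some $c>0$ and all large $B$, the statements (i)--(iii), with some positive rate in (i), remain true for the windows
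\[
 J_0=\big[e^{-B\log^2B},\,e^{-cB}\big],\qquad J_n=\big[nB-e^{-cB},\,nB+e^{-cB}\big],\quad 1\le n\le n_* .
\]
\end{theorem}

We do not prove that a window contains only one mobility edge at fixed $B$. The finite range assumption excludes the Gaussian profile of \cite{E2}. The randomness of the strengths is used only in the bounds on resonances, but it is essential there, since isolated identical impurities are in resonance with each other.

Sections \ref{res} and \ref{msa} reduce localization to an estimate on one box whose size is a power of $B$. This estimate is proven in Section \ref{bar}, and the theorems follow in Section \ref{proof}. The input from percolation theory is established in Section \ref{perc}.

\section{Estimates on resonances}\label{res}

We fix $n_*$ and consider only energies below $(n_*+2)B$. The constants $c,C$ may depend on $V^{(0)},\nu,\mu,n_*$, but not on $B$. We work on a square lattice whose spacing $a'\in[4a,8a]$ satisfies $Ba'^2\in2\pi\bN$. All estimates are uniform in $a'$, so we write them for $a'=1$. Thus $a\le\frac14$ and $B\in2\pi\bN$. The present section does not need $B$ to be large.

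Let $\Pi=-i\nabla-A$ and $T=\Pi_1+i\Pi_2$, so that $H_0=\frac12T^*T$. We write $D(x,r)$ for disks, $S_w$ for the $w$-neighborhood of a set $S$, and $\|\cdot\|_S$ for the norm of $L^2(S)$. Let $\Lambda_L(x)$ be the open square of side $2L+1$ centered at $x\in\bZ^2$, and $\Lambda_L=\Lambda_L(0)$. For such a box $\Lambda$, let $H_\Lambda$ be the operator with potential $V|_\Lambda$ and magnetic periodic boundary conditions, and let $G_\Lambda(E)=(H_\Lambda-E)^{-1}$. For $V=0$ its eigenvalues are the Landau levels, each of multiplicity $B|\Lambda|/2\pi$.

We use two standard consequences of $V\ge0$. If $(H-E)\psi=0$ in $S_w$, then
\begin{equation}\label{cacc}
 \|\Pi\psi\|_S\le C(B^{1/2}+w^{-1})\|\psi\|_{S_w}.
\end{equation}
The diamagnetic inequality for the heat kernel at time $1/B$ gives
\begin{equation}\label{trace}
 \Tr\chi_x\1\big(H\le(n_*+2)B\big)\chi_x\le CB,
\end{equation}
and the same holds for $H_\Lambda$.

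\begin{lemma}\label{uc}
Let $D=D(z,a/2)$ and $r\ge C$. For $f\in H^1_{loc}$,
\begin{equation}\label{uc1}
 \|f\|^2_{D(z,r)}\le e^{CBr^2\log r}\big(\|Tf\|^2_{D(z,3r)}+\|f\|_D^2\big)+e^{-Br^2}\|f\|^2_{D(z,3r)} .
\end{equation}
If $K\ge2B$, and if $(H-E)\psi=0$ and $|V-E|\le K/2$ in $D(z,4r)$, then
\begin{equation}\label{uc2}
 \|\psi\|^2_{D(z,r)}\le e^{CKr^2\log r}\|\psi\|_D^2+e^{-Kr^2}\|\psi\|^2_{D(z,4r)} .
\end{equation}
\end{lemma}

{\it Proof.} For real $\phi$, the operator $e^\phi Te^{-\phi}$ is the operator $T$ of the magnetic field $B-\Delta\phi$, and $[T,T^*]$ is twice the field. If $\Delta\phi=K\ge2B$ near the support of $f$, this gives H\"ormander's inequalities
\[
 \|e^\phi Tf\|^2\ge K\|e^\phi f\|^2,\qquad \|e^\phi T^*f\|^2\ge2K\|e^\phi f\|^2 ,
\]
and hence $\|e^\phi H_0f\|\ge2^{-1/2}K\|e^\phi f\|$.

Take $z=0$ and $\phi=K(|x|^2/4-9r^2\log|x|)$. This function decreases for $0<|x|\le3r$, and
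\[
 \phi(2r)\le\phi(r)-5Kr^2,\qquad \phi(a/8)\le\phi(r)+CKr^2\log r .
\]
Let $\theta$ be a cutoff supported in $a/8\le|x|\le3r$ and equal to one for $a/4\le|x|\le2r$. The first inequality, applied to $\theta f$ with $K=2B$, gives (\ref{uc1}). The last one, applied to $\theta\psi$, gives $cK\|e^\phi\theta\psi\|\le\|e^\phi[H_0,\theta]\psi\|$. Now (\ref{uc2}) follows from (\ref{cacc}). $\Box$

\medskip
The first Wegner estimate holds at all energies, but it is effective only for very short intervals. Its proof combines Lemma \ref{uc} with the spectral averaging method of \cite{CH1}.

\begin{proposition}\label{weg}
Let $E\le(n_*+1)B$, $0<\eps<\frac12$, $I=[E-\eps,E+\eps]$ and $r=(|\log\eps|/B)^{1/4}$. If $\Lambda=\Lambda_L$ with $L\ge r$, then
\[
 \cE\Tr\1_I(H_\Lambda)\le CB|\Lambda|e^{-r}.
\]
Consequently $N$ is continuous, and $N(E+\eps)-N(E-\eps)\le CBe^{-r}$.
\end{proposition}

{\it Proof.} By (\ref{trace}) we may assume that $r$ is large. Call a lattice point $y\in\Lambda$ {\it controlled} if two conditions hold. First, some impurity $x_j$ satisfies $|x_j-y|\le r-1$ and $D_y:=D(x_j,a/2)\subset\Lambda$. Second, the periodic extension of $\sum_iV^{(0)}(\cdot-x_i)|_\Lambda$ is at most $r$ on $D(y,5r)$. These conditions do not involve the strengths, and they fail with probability at most $Ce^{-r}$.

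Extend the eigenfunctions with eigenvalue in $I$ to the plane. Use (\ref{uc2}) with $K=C(B+r)$ at the controlled points and (\ref{trace}) at the others. After summation over $y$, the last term of (\ref{uc2}) contributes at most $\frac12\Tr\1_I(H_\Lambda)$. Also $e^{CKr^2\log r}\le\eps^{-1/10}$. Hence
\begin{equation}\label{wegsum}
 \tfrac12\Tr\1_I(H_\Lambda)\le CB\,\#\{y\mbox{ uncontrolled}\}+\eps^{-1/10}\sum_{y\ {\rm controlled}}\Tr\1_{D_y}\1_I(H_\Lambda).
\end{equation}

Let $\phi_k$ be the normalized Neumann eigenfunctions of $\Pi^2$ on $D_y$. The $k$-th eigenvalue is at least $ck-CB^2$. So for $k_0=\lceil CB^2+\eps^{-1/2}\rceil$,
\[
 \|\psi\|_{D_y}^2\le\sum_{k\le k_0}|\la\phi_k,\psi\ra|^2+C\eps^{1/2}\|\Pi\psi\|^2_{D_y}.
\]
Since $V^{(0)}(\cdot-x_j)\ge c$ on $D_y$, spectral averaging \cite{CH1} bounds the average of $\la\phi_k,\1_I(H_\Lambda)\phi_k\ra$ over $q_j$ by $C\eps$. The sum of $\|\Pi\psi\|^2_{D_y}$ over the eigenfunctions is at most $CB^2$, by (\ref{cacc}) and (\ref{trace}). Thus each trace on the right of (\ref{wegsum}) has an average at most $CB^2\eps^{1/2}$. Since $B^2\eps^{2/5}\le Ce^{-r}$, the first claim follows.

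Finally, the normalized mean eigenvalue counting measures converge to $dN$ as $L\to\infty$, because their Laplace transforms converge by the Feynman--Kac--It\^o formula. $\Box$

\medskip
The second estimate has only polynomial constants, even next to a Landau level. The price is a weight. The idea of scaling all couplings in a Birman--Schwinger operator goes back to Klopp \cite{K}.

\begin{proposition}\label{bs}
Let $E\le(n_*+1)B$ and $E\notin B\bN_0$. Set
\[
 d=\min\{1,\dist(E,B\bN_0)\},\qquad Y=V+d^2,\qquad M_\Lambda=1+\sup\nolimits_\Lambda V .
\]
Then for $s\ge4$
\[
 \bP\big(\|Y^{1/2}G_\Lambda(E)Y^{1/2}\|>CM_\Lambda s\big)\le CB|\Lambda|^2/s .
\]
The same holds, with the same constants, for $\lambda V$ with $0\le\lambda\le1$.
\end{proposition}

{\it Proof.} Let $G=G_\Lambda(E)$, let $G_0$ be the free resolvent on the torus, and let ${\cal K}=V^{1/2}G_0V^{1/2}$. Then
\[
 V^{1/2}GV^{1/2}=1-(1+{\cal K})^{-1}.
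\]
The operator ${\cal K}$ has at most $CB|\Lambda|$ negative eigenvalues, because $G_0$ does. Each of them is homogeneous of degree one in the strengths $q_1,\dots,q_J$ of the impurities that reach $\Lambda$.

Condition on the positions and on the ratios $q_i/\max_jq_j$. Then $t=\log\max_jq_j$ has a density on $(-\infty,0]$ whose logarithmic derivative is bounded by $CJ$. So the density itself is bounded by $CJ$. A given eigenvalue is therefore within $1/s$ of $-1$ with conditional probability at most $CJ/s$. Since $\cE J\le C|\Lambda|$, we have $\|V^{1/2}GV^{1/2}\|\le1+s$ outside an event of the stated probability.

It remains to note that $\|dG_0\|\le1$ and
\[
 dGV^{1/2}=dG_0V^{1/2}\big(1-V^{1/2}GV^{1/2}\big),\qquad d^2G=d^2G_0-dG_0V^{1/2}\,V^{1/2}Gd .\qquad\Box
\]

\section{Localization}\label{msa}

From now on $B$ is large. We use the multiscale scheme of \cite{vDK}, and derive (\ref{dyn}) as in \cite{GK1}. We include the proof because the starting scale must be polynomial in $B$.

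A box $\Lambda_L(x)$ is {\it $(m,E)$-good} if every $L^2$ solution of $(H-E)\psi=0$ in the box satisfies
\[
 \|\chi_x\psi\|\le e^{-mL}\max_{|y-x|_\infty\le L}\|\chi_y\psi\| .
\]
Otherwise it is {\it bad}. The events below are projections of Borel sets, so they are measurable in the completed probability space. Two boxes are {\it separated} if their distance is at least one. The potentials in separated boxes are independent.

We will need the bound
\begin{equation}\label{W}
 \bP\big(\dist(E,\Spec H_{\Lambda_s})\le2e^{-\sqrt\ell}\big)\le e^{-\ell^{1/15}},\qquad B^{10}\le\ell\le s\le\ell^{3/2}.
\end{equation}
It holds for all $E\le(n_*+1)B$ by Proposition \ref{weg}, since then $r\ge c\ell^{1/10}$.

\begin{proposition}\label{ms}
Let $L\ge B^{10}$ and $L^{-1/4}\le m\le\frac12$, and let $I$ be an open interval below $(n_*+1)B-1$. Assume (\ref{W}) for the energies within distance one of $I$, and
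\begin{equation}\label{start}
 \bP\big(\Lambda_L\mbox{ is $(2m,E)$-good for all }E\in I\big)\ge1-L^{-20}.
\end{equation}
Then $I$ is localized with rate $m/3$. The statement applies to $H_0+\lambda V$, $0\le\lambda\le1$, with constants in (\ref{dyn}) that do not depend on $\lambda$.
\end{proposition}

{\it Proof.} Let $L_0=L$, $L_{k+1}=\lfloor L_k^{3/2}\rfloor$, $m_0=2m$ and $m_{k+1}=m_k-20L_k^{-1/2}$. Then $m\le m_k\le1$ for all $k$. Let $p_k$ be the largest probability that two given separated boxes of size $L_k$ are both $(m_k,E)$-bad for some common $E\in I$. We claim that
\begin{equation}\label{pk}
 p_k\le L_k^{-40-k}.
\end{equation}
For $k=0$ this follows from (\ref{start}).

Let $\ell=L_k$ and $\ell'=L_{k+1}$. Call $x$ {\it resonant} at $E$ if $\|G_{\Lambda_s(x)}(E)\|>e^{\sqrt\ell}$ for some $s\in[\ell,\ell']$. Suppose that $x$ is not resonant, and that $\Lambda_{\ell'}(x)$ does not contain four pairwise separated $(m_k,E)$-bad boxes of size $\ell$. Then, for all but $3(4\ell+3)$ values of $s\in[\ell,\ell'-\ell]$, all boxes $\Lambda_\ell(y)$ with $|y-x|_\infty=s$ are good. Call these values regular.

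For a solution $\psi$ in $\Lambda_{\ell'}(x)$, let $F(s)=\max_{|y-x|_\infty\le s}\|\chi_y\psi\|$. Take a cutoff $\theta$ that drops from one to zero in the middle of $\Lambda_s(x)\setminus\Lambda_{s-1}(x)$. Then $\theta\psi=G_{\Lambda_s(x)}(E)[H_0,\theta]\psi$. By (\ref{cacc}), for regular $s$,
\[
 F(s)\le e^{2\sqrt\ell}\max_{|y-x|_\infty=s}\|\chi_y\psi\|\le e^{2\sqrt\ell-m_k\ell}F(s+\ell).
\]
For the other values we use $F(s)\le F(s+1)$. Starting from $s=\ell$, we make at least $\ell'/\ell-15$ regular steps. Hence $\Lambda_{\ell'}(x)$ is $(m_{k+1},E)$-good.

If the centers of two separated boxes of size $\ell'$ are resonant at the same $E\in I$, then two independent operators have eigenvalues within $2e^{-\sqrt\ell}$ of each other, close to $I$. Condition on one of the operators and use (\ref{trace}) and (\ref{W}). The probability is at most $e^{-\ell^{1/20}}$. Four separated bad boxes form two independent pairs. Therefore
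\[
 p_{k+1}\le2(2\ell'+1)^8p_k^2+e^{-\ell^{1/20}},
\]
and (\ref{pk}) follows by induction.

Next let $2L_k+2\le|x-y|_\infty<2L_{k+1}+2$. Outside an event of probability $p_k$, for every $E\in I$ one of $\Lambda_{L_k}(x),\Lambda_{L_k}(y)$ is good. Let $\psi_j$ be the eigenfunctions of $H_\Lambda$ with eigenvalue in $I$, where $\Lambda$ contains both boxes. The Schwarz inequality and (\ref{trace}) give
\[
 \sum_j\|\chi_x\psi_j\|\,\|\chi_y\psi_j\|\le CBL_ke^{-mL_k}.
\]
This bounds $\|\chi_xf(H_\Lambda)\chi_y\|$ for $|f|\le\1_I$. As $\Lambda\nearrow\bR^2$, strong resolvent convergence transfers the bound to $H$, first for continuous $f$ and then for Borel $f$. With (\ref{pk}) this proves (\ref{dyn}). The RAGE theorem then gives pure point spectrum in $I$.

Finally, let $\psi$ be a normalized eigenfunction with eigenvalue $E\in I$ and $\chi_x\psi\ne0$. Then $\Lambda_{L_k}(x)$ is bad for all large $k$. By (\ref{pk}) and the Borel--Cantelli lemma, almost surely all $\Lambda_{L_k}(y)$ with $2L_k+2\le|y-x|_\infty\le L_{k+2}$ are good for large $k$. If $L_{k+1}\le2|y-x|_\infty\le L_{k+2}$, we can iterate the definition of a good box $\lfloor|y-x|_\infty/2L_k\rfloor$ times. This gives $\|\chi_y\psi\|\le e^{-m|y-x|_\infty/3}$. $\Box$

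\section{Barriers}\label{bar}

The following bound on the classical correlation length is proven in Section \ref{perc}.

\begin{proposition}\label{percprop}
We have $0\le E_c<\infty$, and $E_c>0$ if and only if $\nu>\nu_c$. There is an $\alpha<\infty$ with the following property. Let $0<\gamma\le1$, $\xi=C\gamma^{-\alpha}$ and $R\ge b\ge\xi$. Each of the sets
\[
 \{V>E_c-\gamma/2\},\qquad \{V<E_c+\gamma/2\}
\]
contains a path that crosses a given axis-parallel $R\times b$ rectangle lengthwise, with probability at least $1-CRe^{-cb/\xi}$.
\end{proposition}

We fix $L=\lceil B^{10(1+\alpha)}\rceil$ and $\Lambda=\Lambda_L$. An event is {\it overwhelming} if it fails with probability $O(B^{-k})$ for every $k$, uniformly in the energy. We write
\[
 E=nB+\tau,\qquad 0\le n\le n_*,\qquad |\tau|\le B/2 .
\]

The next lemma is the main analytic point. Although the distance of $E$ from the local spectrum may be as small as $\delta$, solutions decay on the scale of the magnetic length.

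\begin{lemma}\label{agmon}
Let $V'$ be real, with $\|V'\|_\infty+\|\nabla^2V'\|_\infty\le M=O(\log B)$ and $|V'-\tau|\ge\delta/4$ everywhere. If $\rho$ is bounded and $|\nabla\rho|\le c\sqrt B$, then every compactly supported $\psi\in H^2$ satisfies
\[
 \|e^\rho\psi\|\le B\,\|e^\rho(H_0+V'-E)\psi\| .
\]
\end{lemma}

{\it Proof.} Let $P$ be the projection onto the $n$-th Landau level and ${\cal R}=(1-P)(H_0-E)^{-1}$. Write $X_\rho=e^\rho Xe^{-\rho}$. The explicit kernel of $P$ gives
\begin{equation}\label{Pker}
 |P_\rho(x,y)|\le CBe^{-B|x-y|^2/8}.
\end{equation}
Moreover
\[
 {\cal R}=\frac1{2\pi i}\oint_{|z-nB|=3B/4}\frac{(H_0-z)^{-1}}{z-E}\,dz .
\]
So the Combes--Thomas estimate, after scaling to $B=1$, gives $\|{\cal R}_\rho\|\le C/B$.

Put $W=V'-\tau$, $\varphi=e^\rho\psi$ and $g=e^\rho(H_0+V'-E)\psi$. Projecting the equation, we get
\[
 P_\rho W\varphi=P_\rho g,\qquad (1-P_\rho)\varphi={\cal R}_\rho(g-V'\varphi).
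\]
Hence
\begin{equation}\label{three}
 \la\varphi,W\varphi\ra=\la\varphi,(P_\rho+W{\cal R}_\rho)g\ra+\la\varphi,[W,P_\rho]\varphi\ra-\la W\varphi,{\cal R}_\rho V'\varphi\ra .
\end{equation}
The function $W$ has a constant sign, so the modulus of the left side is $Z=\||W|^{1/2}\varphi\|^2$. The first term on the right is at most $C\|\varphi\|\|g\|$.

A function of constant sign with $\|\nabla^2W\|_\infty\le M$ satisfies $|\nabla W|^2\le2M|W|$. Taylor's formula therefore gives
\[
 \frac{|W(x)-W(y)|}{|W(x)W(y)|^{1/2}}\le C\Big(\frac M\delta\Big)^{1/2}|x-y|+C\,\frac M\delta\,|x-y|^2 .
\]
By (\ref{Pker}) and the Schur test, the second term in (\ref{three}) is at most $C(M/B\delta)^{1/2}Z=o(Z)$. The third is at most
\[
 \frac{CM}B\Big(\frac{\sup|W|}{\inf|W|}\Big)^{1/2}Z\le\frac{CM}B\Big(1+\frac{8M}\delta\Big)^{1/2}Z=o(Z).
\]
Thus $\delta\|\varphi\|^2\le4Z\le C\|\varphi\|\|g\|$, and $C/\delta\le B$. $\Box$

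\medskip
Let $\tau\ne0$, and let $Y$ be the weight of Proposition \ref{bs}. A closed curve $\Gamma$ is a {\it barrier} of width $w\in[B^{-1},1]$ if every solution of $(H-E)\psi=0$ in $\Gamma_w$ satisfies
\begin{equation}\label{barrier}
 \|\psi\|_{\Gamma_{w/2}}\le\beta\|\psi\|_{\Gamma_w},\qquad\mbox{where}\quad\beta\le e^{-c\log^{3/2}B}\min\Big\{1,\inf_{\Gamma_w}Y\Big\}.
\end{equation}
Let $\widetilde V$ be the potential of the impurities in $\Lambda_{L+1}$. The Poisson tail shows that the event
\begin{equation}\label{M}
 \|\widetilde V\|_\infty+\|\nabla\widetilde V\|_\infty+\|\nabla^2\widetilde V\|_\infty\le M:=\log B
\end{equation}
is overwhelming.

\begin{lemma}\label{circ}
(i) Assume (\ref{M}). If $|V-\tau|\ge\delta/2$ on a closed curve $\Gamma'\subset\Lambda_{L-3}$, then $\Gamma'$ can be deformed into a barrier by moving each point a distance at most one.

(ii) Fix $w\in(0,1]$. If $V=0$ on $\Gamma_w$ and $|\tau|\ge e^{-c(w)B}$, then $\Gamma$ is a barrier.
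\end{lemma}

{\it Proof.} (i) Choose the sign so that $W=\pm(\widetilde V-\tau)\ge\delta/2$ on $\Gamma'$. We push the curve away from the level line by the map $\Phi(x)=x+\nabla W(x)/M$, and set $\Gamma=\Phi(\Gamma')$. Completing the square in Taylor's formula gives
\[
 W(y)\ge W(x)-\tfrac M2|y-\Phi(x)|^2 .
\]
Since the oscillation of $W$ is at most $M$, it follows that
\[
 W\ge\delta/2-M\min\{d_\Gamma^2,1\},\qquad d_\Gamma=\dist(\cdot,\Gamma).
\]
Let $w=(\delta/16M)^{1/2}=\frac14B^{-1/2}\log^{3/2}B$. Then $W\ge\delta/4$ on $\Gamma_{2w}$. In particular $Y\ge B^{-2}$ there.

For $k\ge0$ with $2^kw\le1$, choose a smooth $0\le\zeta_k\le1$ that vanishes for $d_\Gamma\le2^kw$, equals one for $d_\Gamma\ge2^{k+1}w$, and satisfies $|\nabla^2\zeta_k|\le C(2^kw)^{-2}$. Put $\zeta=16\sum_k4^kw^2\zeta_k$. Then $\zeta$ and $\nabla^2\zeta$ are bounded by $C$. Moreover $\zeta=0$ on $\Gamma_w$, and $\zeta\ge\min\{d_\Gamma^2,1\}$ outside $\Gamma_{2w}$. Thus $V'=\widetilde V\pm M\zeta$ satisfies the assumptions of Lemma \ref{agmon} and agrees with $V$ on $\Gamma_w$.

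Apply that lemma to $\theta\psi$, where $\theta=1$ on $\Gamma_{0.8w}$ and $\theta=0$ outside $\Gamma_{0.9w}$, with $\rho=c\sqrt B\,(0.8w-d_\Gamma)_+$. Together with (\ref{cacc}) this gives
\[
 \|\psi\|_{\Gamma_{w/2}}\le B^Ce^{-c\sqrt Bw}\|\psi\|_{\Gamma_w},
\]
which implies (\ref{barrier}).

(ii) With a cutoff as above, $\theta\psi=(H_0-E)^{-1}[H_0,\theta]\psi$. The kernel of the free resolvent is explicit \cite{DMM}. Its modulus is
\[
 (2\pi)^{-1}\big|\Gamma(-E/B)\,U(-E/B,1,s)\big|\,e^{-s/2},\qquad s=B|x-y|^2/2,
\]
in terms of the gamma function and the confluent hypergeometric function $U$. For $s\ge1$ this is at most $CB|\tau|^{-1}e^{-s/4}$. So we may take $\beta=B^C|\tau|^{-1}e^{-cw^2B}$, while $Y\ge\min\{1,\tau^2\}$. $\Box$

\begin{proposition}\label{init}
Let $\tau\neq0$.

(i) If $\gamma=\gamma(E)\ge\delta$, then $\Lambda$ is $(4m,E)$-good with overwhelming probability, where $m=c\gamma^\alpha$.

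(ii) If $\nu<\nu_c$ and $|\tau|\ge e^{-cB}$, then the same holds with a constant $m>0$.
\end{proposition}

{\it Proof.} In case (i) take $\xi\ge2$ from Proposition \ref{percprop}. In case (ii) let $\xi$ be a large constant. Put
\[
 m=1/\xi,\qquad b=\lceil\xi\log^{5/4}B\rceil,\qquad J=\lfloor L/b\rfloor .
\]
We claim that, with overwhelming probability, for each $1\le j<J$ there is a barrier $\Gamma$ that winds around the origin and satisfies $\Gamma_w\subset\Lambda_{(j+1)b}\setminus\Lambda_{jb}$.

In case (i), four rectangle crossings give a circuit in $\Lambda_{(j+1)b-3}\setminus\Lambda_{jb+3}$. We use the set $\{V>E_c-\gamma/2\}$ if $\tau<E_c$, and $\{V<E_c+\gamma/2\}$ if $\tau>E_c$. Then Lemma \ref{circ}(i) applies. In case (ii), choose $w>0$ so small that the disks of radius $a+w$ are still subcritical. Their clusters have diameters with an exponential tail \cite{MR}. So there are circuits that avoid them, and Lemma \ref{circ}(ii) applies.

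By Proposition \ref{bs} and (\ref{W}), we may also assume that
\[
 \|Y^{1/2}G_\Lambda(E)Y^{1/2}\|\le e^{\log^{5/4}B},\qquad\|G_\Lambda(E)\|\le e^{\sqrt L}.
\]
Let $\psi$ be a solution in $\Lambda$, and put $F_j=\|Y^{1/2}\psi\|_{\Lambda_{jb}}$. For the $j$-th barrier, consider the component of $\bR^2\setminus\Gamma$ that contains the origin, and let $\theta_j$ be a smoothed characteristic function of it, with gradient supported in $\Gamma_{w/4}$. Then
\[
 \theta_j\psi=G_\Lambda(E)[H_0,\theta_j]\psi .
\]
By (\ref{cacc}) and (\ref{barrier}), both $\|[H_0,\theta_j]\psi\|$ and $\|Y^{-1/2}[H_0,\theta_j]\psi\|$ are at most $B^Ce^{-c\log^{3/2}B}F_{j+1}$. Since $\theta_j=1$ on $\Lambda_{jb}$, we obtain, with a smaller $c$,
\[
 F_j\le e^{-c\log^{3/2}B}F_{j+1},\qquad \|\chi_0\psi\|\le e^{\sqrt L}F_2 .
\]
Finally $F_J\le B^C\max_y\|\chi_y\psi\|$. The total gain in the exponent is $c(J-2)\log^{3/2}B\ge5mL$, and the loss is $\sqrt L+C\log B\le mL$. $\Box$

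\medskip
At the very bottom of the spectrum we cannot rely on barriers, and the spectral gap of a box is too small for the Combes--Thomas estimate. We use instead a weight that is holomorphic away from the impurities.

\begin{proposition}\label{deep}
Let $0\le E\le e^{-B\log^2B}$ and $\kappa=\log^{-2}B$. Then $\Lambda$ is $(\kappa/2,E)$-good with overwhelming probability.
\end{proposition}

{\it Proof.} Tile the plane by squares $S$ of side $r=\log^{2/3}B$. With overwhelming probability, each square that meets $\Lambda$ contains a disk $D_S$ of radius $a/2$ on which $V\ge c$. Let $\rho=(L-1-|x|)_+$. Identify $\bR^2$ with the complex plane, and define
\[
 \beta_S=\1_S\,\bar\partial\rho-\frac{\1_{D_S}}{|D_S|}\int_S\bar\partial\rho,\qquad f=\rho-\frac1{\pi z}\star\sum_S\beta_S .
\]
Then $\bar\partial f$ is supported on the disks, and $|\bar\partial f|\le Cr^2$. The Cauchy transform of $\beta_S$ is bounded by $Cr^2$. Since $\int\beta_S=0$, it is also bounded by $Cr^3/\dist(\cdot,S)^2$ at distances larger than $r$. Therefore
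\[
 |f-\rho|\le C(r^2+r\log L)=o(1/\kappa).
\]
Moreover $f\in W^{1,p}_{loc}$ for every finite $p$.

Let $\psi$ be a solution in $\Lambda$, and let $\varphi=\theta\psi$, where $\theta$ drops to zero in $\Lambda_L\setminus\Lambda_{L-1}$. We test the equation $(H-E)\varphi=[H_0,\theta]\psi$ against $e^{2\kappa f}\varphi$, and use
\[
 T(e^{2\kappa f}\varphi)=e^{2\kappa f}\big(T\varphi-4i\kappa\,\bar\partial f\,\varphi\big),\qquad e^{2\kappa f}=(1+o(1))e^{2\kappa\rho}.
\]
Since $\kappa|\bar\partial f|=o(V^{1/2})$, the term with $\bar\partial f$ can be absorbed in the real part. As $\rho=0$ on the support of $\nabla\theta$, we obtain
\[
 \int e^{2\kappa\rho}\Big(\tfrac18|T\varphi|^2+\tfrac14V|\varphi|^2-2E|\varphi|^2\Big)\le2\|\varphi\|\,\|[H_0,\theta]\psi\|\le B^C\max_y\|\chi_y\psi\|^2 .
\]
Now apply (\ref{uc1}), with radius $2r$, at the centers of the disks $D_S$. Sum the inequalities with the weights $e^{2\kappa\rho}$, which vary by a bounded factor on the scale $r$. This gives
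\[
 \int e^{2\kappa\rho}\big(|T\varphi|^2+V|\varphi|^2\big)\ge e^{-CBr^2\log r}\int e^{2\kappa\rho}|\varphi|^2 .
\]
Since $r^2\log r=o(\log^2B)$, the term with $E$ is negligible. Hence
\[
 \|\chi_0\psi\|\le e^{B\log^2B-\kappa(L-2)}\max_y\|\chi_y\psi\|.\qquad\Box
\]

\section{Proof of Theorems \ref{main} and \ref{dilute}}\label{proof}

{\it Proof of part (i).} Negative energies lie outside the spectrum. Suppose that $\Lambda$ is $(4m,E)$-good, with $L^{-1/4}\le m\le\frac12$, and that $\|G_\Lambda(E)\|\le e^{\sqrt L}$. If $\psi$ is a solution at an energy $E'$, then
\[
 \psi-(E'-E)G_\Lambda(E)\psi
\]
is a solution at the energy $E$. It follows that $\Lambda$ is $(2m,E')$-good whenever $|E'-E|<e^{-5L}$.

Thus Propositions \ref{init} and \ref{deep}, together with (\ref{W}), give (\ref{start}) for $I=(E-e^{-5L},E+e^{-5L})$. Proposition \ref{ms} shows that $I$ is localized. Since the length of $I$ is fixed, these intervals also cover the Landau levels that lie outside the windows. This proves (i) in both theorems. $\Box$

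\medskip
For the remaining parts we follow the strategy of \cite{BES,GKS1}. Let $H^\lambda=H_0+\lambda V$, and let $\cP_{\lambda,E}$ be its Fermi projection.

\begin{lemma}\label{index}
Let $S\subset[0,1]\times[-1,(n_*+1)B]$ be a connected set that contains no point $(0,nB)$. Suppose that, locally uniformly in $(\lambda,E)\in S$,
\begin{equation}\label{fermi}
 \cE\|\chi_y\cP_{\lambda,E}\chi_0\|\le C_B\la y\ra^{-19/2}.
\end{equation}
Then the Hall conductance is defined, nonrandom and constant on $S$.
\end{lemma}

{\it Proof.} Let $X$ be one of these projections or a difference of two. By (\ref{trace}), the Schatten norm satisfies $\|\chi_{x+y}X\chi_x\|_3^3\le CB\|\chi_{x+y}X\chi_x\|$. The function $u$ varies by at most $C\la y\ra/\la x\ra$ on the union of the cells at $x$ and $x+y$. For fixed $y$, the operators $\chi_{x+y}[X,u]\chi_x$ act between mutually orthogonal subspaces. Since $\sum_x\la x\ra^{-3}<\infty$, stationarity gives
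\begin{equation}\label{comm}
 \big(\cE\|[X,u]\|_3^3\big)^{1/3}\le CB^{1/3}\sum_y\la y\ra\big(\cE\|\chi_yX\chi_0\|\big)^{1/3}.
\end{equation}
The sum converges by (\ref{fermi}). By \cite[Propositions 2.2 and 2.4]{ASS}, $\Tr(\cP-u\cP u^*)^3$ is then minus the Fredholm index of $\cP u\cP$ on the range of $\cP$. Moving the singularity of $u$ changes $\cP u\cP$ by a compact operator. So the index is nonrandom by ergodicity.

Let $(\lambda',E')\to(\lambda,E)$ in $S$. Almost surely $E$ is not an eigenvalue of $H^\lambda$. For $\lambda>0$ this follows from Proposition \ref{weg}, applied to the profile $\lambda V^{(0)}$. Hence $\cP_{\lambda',E'}(H^{\lambda'}+1)$ converges strongly and boundedly. The compact operators $(H^{\lambda'}+1)^{-1}\chi_0$ converge in norm, by the resolvent identity, the Combes--Thomas estimate and the logarithmic growth of $V$. Therefore $\|(\cP_{\lambda',E'}-\cP_{\lambda,E})\chi_0\|\to0$ almost surely.

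By (\ref{fermi}), (\ref{comm}) and dominated convergence, $[\cP_{\lambda,E},u]$ is continuous in the norm on the left of (\ref{comm}). By H\"older's inequality the integer $\cE\Tr(\cP-u\cP u^*)^3$ is continuous on $S$, hence constant. $\Box$

\medskip
{\it Proof of parts (ii) and (iii).} We first show that $\sigma$ is defined and constant near any energy $E_0\in[-1,(n_*+\frac12)B]$ that is not delocalized. There is a $g\in C_0^\infty$, equal to one on an interval $I'$ around $E_0$, for which the supremum in (\ref{deloc}) is finite. For $E\in I'$,
\begin{equation}\label{split}
 \cP_E=g_1(H)+g(H)\cP_E ,
\end{equation}
where $g_1\in C_0^\infty$ does not depend on $E$. The norms $\|\chi_yg_1(H)\chi_0\|$ decay faster than any power, uniformly in $V\ge0$ \cite{GK2}.

In the second term, replace $\cP_E$ by $f_\eps(H)$, where $f_\eps$ is the function $\1_{[-2,E]}$ mollified on the scale $\eps$. Its Fourier transform has $L^1$ norm $O(|\log\eps|)$. Hence, with constants depending on $B$ and $g$,
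\[
 \cE\|\chi_yg(H)\cP_E\chi_0\|\le C|\log\eps|\la y\ra^{-10}+C\big(N(E+\eps)-N(E-\eps)\big)^{1/2}.
\]
Choose $|\log\eps|=\la y\ra^{1/2}$ and use Proposition \ref{weg}. This proves (\ref{fermi}) on $I'$, and Lemma \ref{index} applies.

Next we compute $\sigma$ at $E_n=(n+\frac14)B$. Let $I=(E_n-1,E_n+1)$ and $0\le\lambda\le1$. On the event (\ref{M}), apply Lemma \ref{agmon} with $V'=\lambda\widetilde V$ and $\rho=c\sqrt B\,(L-1-|x|)_+$. It shows that $\Lambda$ is $(1,E)$-good for $H^\lambda$, for all $E\in I$.

Within distance one of $I$ we have $Y\ge1$. So Proposition \ref{bs} with $s=e^{\sqrt\ell/2}$, together with the Poisson tail of $M_\Lambda$, gives (\ref{W}) uniformly in $\lambda$. By Proposition \ref{ms} and (\ref{split}), the bound (\ref{fermi}) holds uniformly on $[0,1]\times\{E_n\}$. At $\lambda=0$ the Fermi projection consists of $n+1$ Landau levels. Therefore
\[
 \sigma(E_n)=n+1,\quad 0\le n\le n_*,\qquad\mbox{while}\qquad\sigma(-1)=0 .
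\]
By (i), $\sigma$ is constant on each of the intervals into which the windows divide $(-\infty,(n_*+\frac12)B]$. This proves (ii). If some window contained no delocalized energy, then $\sigma$ would take the same value on its two sides. This proves (iii). $\Box$

\section{Estimate on the percolation correlation length}\label{perc}

In this section we prove Proposition \ref{percprop}. The combination of box crossing estimates with a randomized exploration is taken from continuum percolation theory, see \cite{DRT,MV,LM}. It gives a sharp threshold in the density, and we convert this into a threshold in the level by a dilation.

For a density $\nu'\in[\nu/2,2\nu]$, a level $h$ and $R\ge1$, let $p(R;\nu',h)$ be the probability that $\{V>h\}$ contains a horizontal crossing of $[-R,R]^2$. It increases with $\nu'$ and decreases with $h$. A rectangle has no horizontal crossing in $\{V>h\}$ exactly if a connected subset of $\{V\le h\}$ joins its top to its bottom.

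{\it Step 1: box crossings.} We use the theorem of K\"ohler-Schindler and Tassion \cite{KST}. It provides an increasing homeomorphism $\Psi$ of $[0,1]$ with the following property. For every positively associated bond percolation on $\bZ^2$ that is invariant under the lattice symmetries, and every rectangle $[-3k,3k]\times[-k,k]$,
\[
 \bP(\mbox{crossing in the long direction})\ge\Psi\big(\bP(\mbox{crossing in the short direction})\big).
\]
Declare an edge of $2^{-j}R\,\bZ^2$ open if $V>h$ along it. This model is invariant, and it is positively associated by the Harris--FKG inequality \cite{LP}. Letting $j\to\infty$, we get the same inequality for $\{V>h\}$. By duality, a $6R\times2R$ rectangle is crossed lengthwise
\begin{equation}\label{rsw}
\begin{split}
 &\mbox{by }\{V>h\}\mbox{ with probability at least }\Psi(p),\\
 &\mbox{by }\{V\le h\}\mbox{ with probability at least }1-\Psi^{-1}(p).
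\end{split}
\end{equation}

{\it Step 2: finite size criterion.} Declare an edge of $4R\,\bZ^2$ open if the $6R\times2R$ rectangle around it is crossed lengthwise and its two end squares are crossed transversally. This model is $1$-dependent. By (\ref{rsw}) and the Peierls argument there is an absolute $\eta>0$ with the following property. If $p(R;\nu',h)>1-\eta$, then $\{V>h\}$ crosses an $R'\times b$ rectangle, $R'\ge b\ge R$, lengthwise with probability at least
\begin{equation}\label{peierls}
 1-CR'e^{-cb/R}.
\end{equation}
If $p(R;\nu',h)<\eta$, the same is true for $\{V\le h\}$.

Call $(\nu',h)$ {\it supercritical at scale} $R$ if the first condition holds at some scale in $[1,R]$. Call it {\it subcritical at scale} $R$ if the second one does. By (\ref{peierls}) no pair is both, whatever the scales.

{\it Step 3: sharp threshold in the density.} Suppose that $(\nu',h)$ is neither at scale $R$. By (\ref{rsw}) and the FKG inequality, each dyadic annulus up to the scale $R$ contains a circuit in $\{V\le h\}$ with probability at least $c$. By independence, $\{V>h\}$ connects a given cell to distance $k\le R$ with probability at most $Ck^{-c}$.

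Regard the marked configurations in the unit cells as independent variables. To determine the crossing event, choose a uniformly random vertical lattice line in $[-R,R]^2$, and explore the components of $\{V>h\}$ in the square that meet it. Each cell is revealed with probability at most $CR^{-c_0}$, for some $c_0>0$. The OSSS inequality \cite{OSSS,DRT} bounds the variance by the sum over the cells of revealment times influence. Thus
\[
 \eta(1-\eta)\le p(1-p)\le CR^{-c_0}\sum_z{\rm Inf}_z ,
\]
where ${\rm Inf}_z$ is the probability that resampling the cell $z$ changes the outcome.

The Poincar\'e inequality for the Poisson process \cite{LP} bounds ${\rm Inf}_z$ by $2\nu'$ times the probability that one additional impurity, placed uniformly in the cell, creates the crossing. By the Margulis--Russo formula \cite{LP}, the sum of these probabilities is $\partial p/\partial\nu'$. Hence $\partial p/\partial\nu'\ge cR^{c_0}$. So for each $h$, the densities that are neither supercritical nor subcritical at scale $R$ form an interval of length at most $C_0R^{-c_0}$.

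{\it Step 4: change of level.} Let $h_c$ be the supremum of the levels $h$ such that $(\nu,h)$ is supercritical at some scale. Clearly $0\le h_c<\infty$. Let
\[
 R=C\gamma^{-2/c_0},\qquad \nu_\pm=\nu\pm2C_0R^{-c_0},
\]
with a large $C$. The pair $(\nu,h_c-\gamma/8)$ is never subcritical, and $(\nu,h_c+\gamma/8)$ is never supercritical. By Step 3, $(\nu_+,h_c-\gamma/8)$ is supercritical at scale $R$, and $(\nu_-,h_c+\gamma/8)$ is subcritical at scale $R$. By (\ref{peierls}), their crossing probabilities at the scale $R^2$ are larger than $1-\eta/2$ and smaller than $\eta/2$, respectively.

Dilate the configuration of density $\nu_\pm$ by the factor $\lambda=(\nu_\pm/\nu)^{1/2}$. The result has density $\nu$ and profile $V^{(0)}(\cdot/\lambda)$, which differs from $V^{(0)}$ by at most $CR^{-c_0}$. With probability larger than $1-\eta/2$, no cell near $[-2R^2,2R^2]^2$ contains more than $\log R$ impurities. Then the two profiles generate potentials that differ on this square by at most $CR^{-c_0}\log R\le\gamma/8$.

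It follows that $(\nu,h_c-\gamma/4)$ is supercritical and $(\nu,h_c+\gamma/4)$ is subcritical, both at the scale $2R^2$. Now (\ref{peierls}) gives the crossing estimate of the proposition, with $\alpha=4/c_0$ and with $h_c$ in place of $E_c$. By the Borel--Cantelli lemma, $\{V>h\}$ has an unbounded component for $h<h_c$ and has none for $h>h_c$. Thus $h_c=E_c$.

Finally, $p$ is right-continuous in $h$, so $E_c>0$ exactly if $(\nu,0)$ is supercritical at some scale. This is an open condition on $\nu$. The set $\{V>0\}$ is the union of the disks $D(x_i,a)$, whose crossing probabilities tend to one for $\nu>\nu_c$ and to zero for $\nu<\nu_c$ \cite{MR}. Hence the condition holds if and only if $\nu>\nu_c$. $\Box$

\end{document}
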